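# Spectra of critical record trees: absolute continuity, localization and Poisson statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The record graph of a centered, skip-free to the left random walk is a unimodular Eternal Galton-Watson Tree. It is also the local limit of large critical Galton-Watson trees, among them the uniform labelled tree. Its adjacency operator is studied for every critical offspring distribution with finite positive variance.

It is shown that the expected spectral measure has no singular continuous part. It is the sum of the atoms produced by finitely supported eigenvectors and of an absolutely continuous measure with full support. Nevertheless, the operator has almost surely a basis of exponentially localized eigenvectors. Finally, near a typical energy, the eigenvalues of the Galton-Watson tree conditioned to have $n$ vertices converge, on the scale $1/n$, to a Poisson process.

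## 1. Introduction

Let $\pi$ be a probability distribution on $\{0,1,2,\dots\}$. Let $(X_n)_{n\in\mathbb Z}$ be i.i.d., with $X_0+1$ of law $\pi$, and let $S$ be the walk with $S_0=0$ and $S_{n+1}-S_n=X_n$. Joining each integer $i$ to the first $n>i$ with $S_n\ge S_i$, when there is one, produces the *record graph* $T$. Baccelli and Roy Choudhury [4] showed that $T$ consists of finite trees when the drift is negative, is a two-ended tree when it is positive, and is a one-ended tree when it is zero.

Let $A$ be the adjacency operator of $T$ on $\ell^2(\mathbb Z)$, and let $\mu$ be the expectation of its spectral measure at the vertex $0$. For negative drift, $\mu$ is purely atomic. For positive drift, it has a continuous part by a theorem of Bordenave, Sen and Virág [7]. This paper is about the critical phase: **throughout, $\pi$ has mean $1$ and variance in $(0,\infty)$.**

In this phase, $\mu$ is also the limit of the empirical eigenvalue distribution of $\mathcal T_n$, the Galton-Watson tree conditioned to have $n$ vertices [2, 6, 7]. When $\pi$ is Poisson, $\mathcal T_n$ is the uniform labelled tree. Three questions are considered.

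- (Q1) What is the Lebesgue decomposition of $\mu$?
- (Q2) Are the eigenvectors of $A$ localized?
- (Q3) How are the eigenvalues of $\mathcal T_n$ arranged on the scale $1/n$?

The common difficulty is that the only randomness is the shape of the tree. There is no continuous parameter over which to average, and the atoms of $\mu$ are dense in its support.

### 1.1. Some terminology

Trees are rooted and ordered, and a vertex counts among its own descendants. For a finite forest $t$, $|t|$ is its number of vertices, $A_t$ its adjacency matrix, and $\operatorname{spec}t$ the spectrum of $A_t$. A *GW tree* is a Galton-Watson tree with offspring distribution $\pi$.

Let $o=v_0=0$, let $v_j$ be the $j$-th ancestor of $o$, and let $T_j$ be the descendant tree of $v_j$. The path $(v_j)$ is the *spine*. For $j\ge1$, the *bush* $B_j$ is $T_j\setminus T_{j-1}$, and $T_{[a,b]}$ is the subtree formed by $B_a,\dots,B_b$. Two facts from [4] are used.

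- (F1) $T_0$ is a GW tree. For $j\ge1$, the number of children of $v_j$ has the size-biased law, $v_{j-1}$ has a uniform rank among them, and the others carry GW trees. All these choices are independent.
- (F2) The vertex $i$ has $X_{i-1}+1$ children, its descendants form an interval with right end $i$, and the order of $\mathbb Z$ is the depth-first order of $T$.

Removing the edges of the spine is a bounded perturbation which turns $A$ into a direct sum of finite matrices. Hence $A$ is essentially self-adjoint. The spectral measure of a vector $y$ is denoted by $\mu_y$, or by $\mu^{A'}_y$ for another operator $A'$.

Let $\Pi$ be the projection onto the orthogonal complement of the finitely supported eigenvectors of $A$, and put
$$\sigma=\mathbb E\,\mu_{\Pi\delta_o}.$$
Then $\mu-\sigma$ is a positive measure carried by the countable set of eigenvalues of finite trees.

### 1.2. Statement of the results

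Let $d_{\max}=\sup\{d:\pi(d)>0\}$. The answer to (Q1) is the main result.

**Theorem 1 (Absolute continuity).** *The measure $\sigma$ has a density $\rho$. Its support is $[-2\sqrt{d_{\max}},2\sqrt{d_{\max}}]$, which means $\mathbb R$ if $d_{\max}=\infty$. In particular, $\mu$ has a non-zero absolutely continuous part and no singular continuous part.*

Concerning (Q2), this density is entirely an effect of averaging.

**Theorem 2 (Localization).** *There is a constant $c>0$ such that, almost surely, $\ell^2(\mathbb Z)$ has an orthonormal basis of eigenvectors $\psi$ of $A$, each satisfying $\sum_{x\in B_r}|\psi(x)|^2=O(e^{-cr})$.*

Concerning (Q3), let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\mathcal T_n$, and let $n\to\infty$ along the sizes that have positive probability.

**Theorem 3 (Poisson statistics).** *For every smooth, compactly supported $F\ge0$,*
$$\mathbb E\exp\Big(-\sum_{i=1}^nF\big(n(\lambda_i-E)\big)\Big)\longrightarrow\exp\Big(-\rho(E)\int_{\mathbb R}(1-e^{-F})\Big)\quad\text{in }L^1_{\rm loc}(dE).$$
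*Thus, if $E$ has a density and is independent of $\mathcal T_n$, then $\sum_i\delta_{n(\lambda_i-E)}$ converges in law to a Poisson process with intensity $\rho(E)$.*

It is not shown that $\rho>0$ almost everywhere on the support, nor that the convergence in Theorem 3 holds at almost every fixed $E$.

### 1.3. Literature and novelty

Bhamidi, Evans and Sen [6] proved that the limiting spectral distribution of uniform trees has a dense set of atoms, and asked whether it also has a continuous component. The criterion of [7] requires two ends, and the present tree, for Poisson $\pi$, is named there as an example outside its scope. Salez [17] described the atoms of general unimodular trees. Arras and Bordenave [3] obtained absolutely continuous spectrum for supercritical Galton-Watson trees with small relative variance, which is a delocalized regime.

Along the spine, $A$ resembles a one-dimensional Anderson model with discrete disorder. For that model, Carmona, Klein and Martinelli [10] proved localization and showed that the density of states can have a singular continuous part. Bourgain [8] obtained a smooth density for certain small algebraic couplings. Theorem 1 needs no small parameter. The reason is that the spheres of a critical tree grow, so that an eigenvalue receives many independent perturbations at every small scale.

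Several ideas are borrowed. The use of unitary representations of $SL_2$ goes back to Furstenberg [11] and to Shubin, Vakilian and Wolff [18]. Separation of algebraic numbers and smoothing scale by scale are familiar from Bernoulli convolutions [9, 20]. Imbrie [12] used distant discrete disorder to spread eigenvalues. Proposition 8 plays the role of spectral averaging in the Simon-Wolff method [19]. Section 6 follows the block scheme of Minami [16], which was applied to trees with continuous disorder in [1].

## 2. Preliminaries

The letters $c,C$ denote positive constants which may change from line to line. The notation $O(k^{-\infty})$ means $O(k^{-p})$ for every $p$. An integer $d\ge2$ with $\pi(d)>0$ is fixed.

### 2.1. Green functions and transfer matrices

For a vertex $y$ with finite descendant tree $t_y$, let $G_y(z)=(z-A_{t_y})^{-1}(y,y)$. The Green function of a tree is that of its root. Its poles are real and simple, with positive residues, and
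$$1/G_y=z-\sum_{y'\text{ child of }y}G_{y'}.\tag{1}$$

Let $y_0,\dots,y_g$ be a downward path. Its $i$-th *side potential* $U_i$ is the sum of $G_{y'}$ over the children $y'\ne y_{i+1}$ of $y_i$. Put
$$M(a)=\begin{pmatrix}a&-1\\1&0\end{pmatrix},\quad M(y_0,y_g)=M(z-U_{g-1})\cdots M(z-U_0),\quad W(y_0,y_g)=\prod_{i<g}G_{y_i}.$$
Induction on (1) gives
$$1/W(y_0,y_g)=D-G_{y_g}D',\qquad\text{where }(D,D')^{\sf T}=M(y_0,y_g)e_1.\tag{2}$$

Suppose that two trees with root $y$ agree outside the disjoint descendant trees of vertices $a_1,\dots,a_N$. Subtracting the two versions of (1) and iterating gives
$$G_y-G'_y=\sum_iW(y,a_i)\,W'(y,a_i)\,(G_{a_i}-G'_{a_i}).\tag{3}$$

The Schur complement of $z-A_{t_{y_0}}$ onto a path is tridiagonal. By Cramer's rule, the resolvent has entry $W(y_0,y_g)G_{y_g}$ at $(y_0,y_g)$, and entry $D'W(y_0,y_g)$ at $(y_{g-1},y_{g-1})$.

For $L\ge1$, call a tree *$L$-nonresonant at $E\in\mathbb R$* if the spectra of all its descendant trees are at distance at least $e^{-L}$ from $E$. In such a tree, at $z=E$, one has $|G_{y_g}|\le e^L$ and $|D'W|\le e^L$. So (2) yields
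$$\big|\log|W(y_0,y_g)|+\log|M(y_0,y_g)e_1|\big|\le3L.\tag{4}$$
Formulas (2)–(4) remain valid when the descendant tree of $y_g$, or of $a_i$, is deleted and its Green function is read as $0$.

Let $V_i$ be the sum of $G_y$ over the children $y$ of $v_i$ in $B_i$. The $V_i$ are i.i.d. Put $M_{[a,b]}=M(z-V_b)\cdots M(z-V_a)$, and let $\Gamma=\Gamma_{[a,b]}$ be the resolvent of $T_{[a,b]}$. By Cramer's rule and $\det M_{[a,b]}=1$, the entries of $\Gamma(v_a,v_b)M_{[a,b]}$ are, up to sign,
$$1,\quad\Gamma(v_a,v_a),\quad\Gamma(v_b,v_b),\quad\Gamma(v_a,v_a)\Gamma(v_b,v_b)-\Gamma(v_a,v_b)^2.$$
With the Hilbert-Schmidt norm on $2\times2$ matrices, it follows that
$$|\Gamma(v_a,v_b)|\,\|M_{[a,b]}\|\le5\max(1,\|\Gamma\|)^2.\tag{5}$$

### 2.2. Cyclic subspaces

Write $A_j=A_{T_j}$ and $G_j=G_{v_j}$, and let $\Lambda_j$ be the set of poles of $G_j$. The cyclic subspace $\mathcal C_j$ of $\delta_{v_j}$ under $A_j$ has an orthonormal basis of real eigenvectors $\varphi_{j,\lambda}$, $\lambda\in\Lambda_j$, none of which vanishes at $v_j$. Its orthogonal complement $\mathcal N_j$ in $\ell^2(T_j)$ is spanned by the eigenvectors vanishing at $v_j$.

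An *extension* of $T_j$ is obtained by taking a disjoint forest and joining it to $v_j$ by at most one edge. The eigenvectors in $\mathcal N_j$ remain eigenvectors in every extension. Hence the spaces $\mathcal N_j$ increase, and their union is the span of the finitely supported eigenvectors of $A$.

Write $G_j=P_j/Q_j$ with $P_j,Q_j$ monic and coprime, and put
$$H_j=Q_j\,(z-A_j)^{-1}(o,v_j)=Q_jG_0\cdots G_j.$$
By (1), the zeros of $P_{i+1}$ are the poles of $G_i+V_{i+1}$, and these poles cannot cancel. Therefore $H_0=P_0$ and
$$\frac{H_{i+1}}{H_i}=\frac{P_{i+1}}{Q_i}=\prod_{\lambda\text{ pole of }V_{i+1},\ \lambda\notin\Lambda_i}(z-\lambda).\tag{6}$$
A point $z\in\mathbb C$ is *alive at time $j$* if the polynomial $H_j/H_0$ does not vanish at $z$. Equivalently, there is no $i<j$ with $V_{i+1}(z)=\infty$ and $G_i(z)\neq\infty$.

By Cramer's rule, $Q_j$, $P_j$ and $H_j$ divide the characteristic polynomials of $T_j$, $T_j\setminus\{v_j\}$ and $T_j\setminus\{v_0,\dots,v_j\}$ respectively. They are thus monic integer polynomials. The squared eigenvalues of a forest with at most $n$ vertices sum to at most $2n$, so $\prod(1+|\lambda_i|)\le3^n$. Hence, if $|T_j|\le n$, the coefficients of each of the three polynomials have absolute sum at most $3^n$.

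**Lemma 4.** *Let $y\in\mathcal C_0$, and let $y_i$ be its projection on $\mathcal C_i$. Then $y_i\to\Pi y$. Moreover, $y_i-y_{i+1}$ is a sum of finitely supported eigenvectors whose eigenvalues belong to $\Lambda_i$, are alive at time $i$, and are poles of $V_{i+1}$.*

*Proof.* The vector $y-y_i$ is the projection of $y$ on $\mathcal N_i$. This gives the convergence, and shows that $y_i-y_{i+1}$ is the projection of $y_i$ on $\mathcal N_{i+1}$. In the identity
$$Q_i\,\langle y,(z-A_i)^{-1}\delta_{v_i}\rangle=(H_i/H_0)\cdot Q_0\langle y,(z-A_0)^{-1}\delta_o\rangle,$$
the last factor is a polynomial. Evaluating at $\lambda\in\Lambda_i$ shows that $y\perp\varphi_{i,\lambda}$ unless $\lambda$ is alive at time $i$.

Now let $\psi\in\mathcal N_{i+1}$ be an eigenvector which is not orthogonal to $\varphi_{i,\lambda}$. Its restrictions to the subtrees below $v_{i+1}$ satisfy the eigenvalue equation. So its eigenvalue is $\lambda$, and $\psi(v_i)\ne0$. By the equation at $v_{i+1}$, $\psi$ is non-zero at a second child of $v_{i+1}$. Thus $\lambda$ is a pole of $V_{i+1}$. ∎

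The projection of $\delta_o$ on $\mathcal C_j$ is denoted by $\xi_j$.

The spectral theorem is used in the following form. For a self-adjoint adjacency operator $A'$, there are a measure $\mathfrak m$ and an isometry $y\mapsto\tilde y$ into $L^2(\mathfrak m;\ell^2)$ which carries $A'$ to multiplication by $\lambda$. Then $\mu^{A'}_y=|\tilde y|^2\mathfrak m$. For $\mathfrak m$-almost every $\lambda$, the function $x\mapsto\tilde\delta_x(\lambda)$ solves the eigenvalue equation at every vertex.

### 2.3. Switches and volume growth

A GW tree reaches generation $r$ with probability of order $1/r$, and has more than $n$ vertices with probability $O(n^{-1/2})$ [13, 14]. Since the size-biased law has finite mean, it follows that $\mathbb E|B_1|^{2/5}<\infty$.

Rooted at $v_1$, the tree $T_{[1,\infty)}$ is Kesten's size-biased tree $\hat t$. Denote its spine by $y_0,y_1,\dots$ and its generation sizes by $Z_g$, so that $\mathbb EZ_g=1+g\operatorname{Var}\pi$. Let $\hat t^{(g)}$ be $\hat t$ with the descendant tree of $y_g$ replaced by an independent GW tree. For a GW tree $t$ and $f\ge0$, the many-to-one formula [14] reads
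$$\mathbb E\sum_{x\text{ in generation }g}f(t,x)=\mathbb E f(\hat t^{(g)},y_g).\tag{7}$$

Fix two ordered trees $\tau^+,\tau^-$, each having three vertices with $d$ children and otherwise only leaves. In $\tau^+$, these three vertices are the root and two of its children. In $\tau^-$, they are the root, a child and a grandchild. Both trees have $3d+1$ vertices and the same probability under the GW law. Their Green functions $g^+,g^-$ differ, since their roots lie on different numbers of closed walks of length $4$.

A *switch* is a vertex, off the spine, whose descendant tree is $\tau^+$ or $\tau^-$. It has a *sign*, and *flipping* it exchanges the two trees. Switches cannot be nested, and a flip does not change the set of switches. So, given the *skeleton* of a GW tree, that is, the tree with its signs forgotten, the signs are independent and uniform.

Let $Z^*_r$ count the vertices at distance $r$ from $o$ that have at least $3d+1$ descendants. The event
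$$\Omega_K=\{|T_r|\le r^3\text{ and }Z^*_r\ge r^{0.99}\text{ for all }r\ge K\}$$
is invariant under flips.

**Lemma 5.** *$\mathbb P[\Omega_K]\to1$ as $K\to\infty$.*

*Proof.* The Marcinkiewicz-Zygmund law gives $|T_r|=o(r^{5/2})$ almost surely. By (7), $1/Z_r$ is a supermartingale whose mean is the probability that a GW tree reaches generation $r$. Hence
$$\mathbb P\Big[\inf_{r\ge2^i}Z_r\le2^{0.995i}\Big]\le C2^{-0.005i},$$
and $Z_r\ge r^{0.994}$ eventually. Given the first $r$ generations, the vertices of generation $r$ off the spine carry independent GW trees. Chernoff's bound and the Borel-Cantelli lemma complete the proof. ∎

Put $\sigma_K=\mathbb E[\mu_{\Pi\delta_o}\mathbf 1_{\Omega_K}]$. These measures increase to $\sigma$.

## 3. A Wegner estimate for the record graph

The main result of this section is Proposition 8. It says that the spectral measure of $\xi_j$ is unlikely to charge a very short interval chosen independently of $T_j$. Exact coincidences are treated first.

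Let $B^*$ be the bush whose root has $d-1$ children, all leaves. Let $B^{**}$ be obtained from it by giving $d$ leaves to one of these children. Both have positive probability.

**Lemma 6.** *The following bounds hold with constants independent of $z$, $x$ and $E$.*

1. *For $z\in\mathbb C$ and $x\in\mathbb C\cup\{\infty\}$,* $\ \mathbb P[G_j(z)=x,\ z\text{ alive at time }j\mid T_0]\le Ce^{-cj}$.
2. *For transcendental $E\in\mathbb R$ and $R\geq 1$,* $\ \mathbb P[\|M_{[1,j]}(E)\|\le R]\le CR^2e^{-cj}$.

*They remain true if some of the bushes are conditioned to belong to $\{B^*,B^{**}\}$.*

*Proof.* Let $\mathsf U_i$ be the unitary operator induced by $M(z-V_i(z))$. It acts on $\ell^2(\mathbb{CP}^1)$, with counting measure, in case 1, and on $L^2(\mathbb R^2)$ in case 2. On $\mathbb{CP}^1$, the action is $x\mapsto1/(z-V_i-x)$. If $V_i(z)=\infty$, let $\mathsf U_i$ send $\delta_\infty$ to $\delta_0$ and every other basis vector to zero.

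The *claim* is that every product of five consecutive operators $\mathbb E\mathsf U_i$ has norm at most $1-c$. It implies case 1, where the probability equals $\langle\delta_x,\mathbb E\mathsf U_j\cdots\mathbb E\mathsf U_1\delta_{G_0(z)}\rangle$. Case 2 follows by testing the product on the indicator of the unit disc, because the image of this disc under $M\in SL_2(\mathbb R)$ contains the disc of radius $1/\|M\|$.

The potentials of $B^*$ and $B^{**}$ are $V=(d-1)/z$ and $V+u$, where $u=d/(z(z^2-d))$. If $z\in\{0,\pm\sqrt d\}$, one of them is infinite. The corresponding operator has square zero, which gives the claim.

Otherwise, put $a=z-V$, $M=M(a)$ and $N_fx=x-u\det(f,x)f$. Then $M(a-u)=N_{e_1}M$. So the product of five consecutive matrices takes each of the values
$$M^5,\qquad N_{M^ie_1}M^5\quad(0\le i\le4)$$
with probability bounded below.

One has $\det(e_1,Me_1)=1$ and $\det(e_1,M^4e_1)=a^3-2a$. Moreover, $|u|$ is bounded below on bounded sets, and $u(a^3-2a)\to d$ as $|z|\to\infty$. Hence, for one of the vectors $f\in\{Me_1,M^4e_1\}$, the number $\theta=u\det(e_1,f)$ satisfies $|\theta|\ge c_0$, with $c_0>0$ independent of $z$. In the basis $(e_1,f)$,
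$$N_{e_1}=\begin{pmatrix}1&-\theta\\0&1\end{pmatrix},\qquad N_f=\begin{pmatrix}1&0\\\theta&1\end{pmatrix}.$$

Let $p=\lceil3/c_0\rceil$. The set $\{|x_1|\le|x_2|\}$ and its images under $N_{e_1}^p$ and $N_{e_1}^{2p}$ are disjoint. The same holds for $\{|x_2|\le|x_1|\}$ and $N_f$. A unit vector moved by at most $\epsilon$ by both matrices therefore has norm at most $3^{-1/2}+2p\epsilon$ on each of these two sets. As they cover the space, $\epsilon$ is bounded below.

Thus two of the products listed above send any given unit vector to points at a distance bounded below. The parallelogram identity now gives the claim. ∎

**Corollary 7.** *For $y\in\mathcal C_0$,* $\ \mathbb P[y_i\ne y_j\text{ for some }i>j\mid T_0]\le Ce^{-cj}$. *This remains true if $B_1,\dots,B_j$ are conditioned to belong to $\{B^*,B^{**}\}$.*

*Proof.* By Lemmas 4 and 6, given $B_{i+1}$, the probability that $y_{i+1}\ne y_i$ is at most
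$$\min(1,C|B_{i+1}|e^{-ci})\le(C|B_{i+1}|e^{-ci})^{2/5}.$$
Take expectations and sum over $i\ge j$. ∎

The passage to short intervals uses Mahler's bound [15]: if a non-zero integer polynomial has degree at most $N$ and coefficients of absolute sum at most $R$, then its distinct roots are at least $(NR)^{-N}$ apart.

**Proposition 8.** *Fix a forest with self-adjoint adjacency operator and a vertex $v'$ in it. Let $A'$ be the adjacency operator of the extension of $T_j$ obtained by joining $v_j$ to $v'$. For every interval $I\subset[-e^j,e^j]$ of length at most $\exp(-j^{21})$,*
$$\mathbb E\big[\mu^{A'}_{\xi_j}(I);\,|T_j|\le j^3\big]\le Ce^{-cj},$$
*with constants independent of the forest and of $I$.*

*Proof.* Assume that $j$ is large, drop the index $j$, and put $n=j^3$ and $\eta=e^{-n^7}$.

*Step 1: two identities.* For $\varphi=\varphi_{j,\lambda'}$, one has $(\lambda-\lambda')\tilde\varphi=\varphi(v)\tilde\delta_{v'}$. For $\lambda\notin\Lambda$, this gives $\tilde\xi=(H/Q)\tilde\delta_{v'}$ and $\tilde\delta_v=(P/Q)\tilde\delta_{v'}$. For $\lambda\in\Lambda$, it gives $\tilde\delta_{v'}=0$ and $\tilde\xi=(H/P)\tilde\delta_v$. Hence
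$$\mu^{A'}_\xi=\frac{H^2}{P^2+Q^2}\big(\mu^{A'}_{\delta_v}+\mu^{A'}_{\delta_{v'}}\big),\qquad P^2\mu^{A'}_\xi=H^2\mu^{A'}_{\delta_v}.\tag{8}$$
If $m$ is the diagonal resolvent entry of the fixed forest at $v'$, then
$$(z-A')^{-1}(v,v)=\frac P{Q-mP},\qquad(z-A')^{-1}(v',v')=\frac{mQ}{Q-mP}.\tag{9}$$

*Step 2: arithmetic bounds.* Let $\mathcal P$ be the set of non-zero integer polynomials of degree at most $2n$ whose coefficients have absolute sum at most $2\cdot9^n$. Mahler's bound, applied to products of two members, shows that distinct roots of members of $\mathcal P$ are at least $e^{-n^3}$ apart. So any real point is at distance at least $e^{-n^3}/2$ from all roots of $P$, or from all roots of $Q$. Therefore
$$P^2+Q^2\ge e^{-4n^4}\quad\text{on }\mathbb R.\tag{10}$$
Also, $P,Q,H$ and $H'$ are bounded by $e^{n^2}$ on $\{|z|\le e^j+2\}$.

*Step 3: reduction to an exact coincidence.* Take $E\in I$ and $z=E+i\eta$. Call a value of $T_j$ with at most $n$ vertices *exceptional* if $|Q-mP|\le\sqrt\eta\,(1+|m|)$ at $z$. The mass that a measure gives to $I$ is at most $2\eta$ times the modulus of its Stieltjes transform at $z$. So, for the other values, (8)–(10) give
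$$\mu^{A'}_\xi(I)\le2\sqrt\eta\,e^{3n^2+4n^4}\le e^{-j}.$$

Let $(P,Q)$ and $(\bar P,\bar Q)$ come from two exceptional values, and put $f=P\bar Q-\bar PQ$. The identities
$$f=P(\bar Q-m\bar P)-\bar P(Q-mP),\qquad mf=Q(\bar Q-m\bar P)-\bar Q(Q-mP)$$
give $|f(z)|\le4e^{n^2}\sqrt\eta\le\eta^{1/3}$. So either $f=0$, or $f\in\mathcal P$ has a root within $\eta^{1/(6n)}\le e^{-n^5}$ of $z$.

The disc of radius $e^{-n^5}$ around $z$ contains at most one point $z_0$ which is a root of a member of $\mathcal P$. Put $z_0=z$ if there is none. In all cases $f(z_0)=0$, so $G_j(z_0)$ is the same for all exceptional values.

By Lemma 6, the exceptional values with $H(z_0)\ne0$ have total probability at most $Ce^{-cj}$. For those with $H(z_0)=0$, one has $|H|\le3e^{n^2-n^5}$ on $I$. Then (8) and (10) give $\mu^{A'}_\xi(I)\le e^{-j}$ again. ∎

The tree outside $T_j$ is independent of $T_j$. So Proposition 8 and Corollary 7 show that, for every interval $I\subset[-K,K]$ of length at most $2e^{-s}$, $s\geq1$,
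$$\sigma_K(I)\le C_K\exp(-cs^{1/21}).\tag{11}$$

## 4. Localization of the eigenvectors

Theorem 2 is proved after two lemmas. The second one is a finite-volume approximation which is also needed in Sections 5 and 6.

Let $r$ be large and $j=\lfloor r^{1/50}\rfloor$. Let $j<a\le b\le2r$, with $b-a+1\ge r/2$. For a constant $c_1>0$, let $\mathcal R_{a,b}$ be the set of $E\in[-r^2,r^2]$ at which one of the following conditions fails.

- $E$ is at distance more than $e^{-\sqrt r}$ from the spectra of $T_{[a,b]}$ and of the forests $B_i\setminus\{v_i\}$, $a\le i\le b$.
- $|\Gamma_{[a,b]}(v_a,v_b)|\le e^{-c_1r}$ at $z=E$.

**Lemma 9.** *There is a choice of $c_1$ such that, for each $K$ and for $A'\in\{A,A_b\}$,*
$$\mathbb E\big[\mu^{A'}_{\xi_j}(\mathcal R_{a,b});\,\Omega_K\big]=O(r^{-\infty}).$$

*Proof.* By (5), if only the second condition fails, then $\|M_{[a,b]}(E)\|\le e^{2c_1r}$. Consider the set of $E\in[-r^2,r^2]$ satisfying this inequality. For small $c_1$, its expected Lebesgue measure is at most $Ce^{-cr}$, by Lemma 6. It has at most $C|T_{[a,b]}|$ components, because $\|M_{[a,b]}(E)\|^2$ is a rational function of at most that degree.

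So, outside an event of probability $Ce^{-cr}$, the set $\mathcal R_{a,b}$ is covered by $C|T_{[a,b]}|$ intervals of length $2e^{-\sqrt r}\le\exp(-j^{21})$. These intervals are independent of $T_j$, and on $\Omega_K$ there are $O(r^3)$ of them. Condition on the tree outside $T_j$ and apply Proposition 8. ∎

Let $\beta_r$ be the sum of $\varphi_{r,\lambda}(o)^2$ over those $\lambda\in\Lambda_r$ for which $|\varphi_{r,\lambda}(v_r)|>e^{-c_1r}$.

**Lemma 10.** *One has $\mathbb E[\beta_r;\Omega_K]=O(r^{-\infty})$. For every extension of $T_r$, with operator $A'$, every bounded Lipschitz function $f$, and $y\in\{\xi_r,\delta_o\}$,*
$$\Big|\int f\,d\mu^{A'}_y-\int f\,d\mu^{A_r}_y\Big|\le2\|f\|_\infty\sqrt{\beta_r}+\operatorname{Lip}(f)\,|T_r|\,e^{-c_1r}.$$

*Proof.* On $\Omega_K$, one has $\Lambda_r\subset[-r^2,r^2]$. For $\lambda\in\Lambda_r\setminus\mathcal R_{j+1,r}$, the eigenvalue equation gives $\varphi_{r,\lambda}(v_r)=\Gamma_{[j+1,r]}(v_r,v_{j+1})\varphi_{r,\lambda}(v_j)$, which has modulus at most $e^{-c_1r}$. Thus $\beta_r\le\mu^{A_r}_{\xi_r}(\mathcal R_{j+1,r})$. Lemma 9 and Corollary 7 give the first statement.

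For the second, the operator $f(A')-f(A_r)$ vanishes on $\mathcal N_r$. For $\varphi=\varphi_{r,\lambda}$,
$$\|(f(A')-f(\lambda))\varphi\|\le\operatorname{Lip}(f)\|(A'-\lambda)\varphi\|\le\operatorname{Lip}(f)|\varphi(v_r)|.$$
Apply this to the components of $\xi_r$ that are not counted in $\beta_r$. The remaining components sum to a vector of norm $\sqrt{\beta_r}$. ∎

*Proof of Theorem 2.* Put $a=\lfloor r/2\rfloor$, $b=2r$ and $\mathcal R^r=\mathcal R_{a,b}\cup\mathcal R_{a,r-1}\cup\mathcal R_{r+1,b}$. Let
$$\mathcal S_q=[-q,q]\setminus\bigcup_{r\ge q}\mathcal R^r.$$
By Lemmas 5 and 9 and Corollary 7, almost surely $\sum_r\mu_{\Pi\delta_o}(\mathcal R^r)<\infty$. Hence $\mu_{\Pi\delta_o}$ is carried by $\bigcup_q\mathcal S_q$.

Let $r\ge q$, and let $\psi$ solve the eigenvalue equation at $\lambda\in\mathcal S_q$. The resolvent identity gives
$$\Gamma_{[a,b]}(v_a,v_r)=\Gamma_{[a,r-1]}(v_a,v_{r-1})\,\Gamma_{[a,b]}(v_r,v_r),$$
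and likewise on the other side of $v_r$. Therefore
$$|\psi(v_r)|\le e^{\sqrt r-c_1r}\big(|\psi(v_{a-1})|+|\psi(v_{b+1})|\big),\qquad\sum_{x\in B_r}|\psi(x)|^2\le\big(1+|B_r|e^{2\sqrt r}\big)|\psi(v_r)|^2.$$

Take $\psi(x)=\tilde\delta_x(\lambda)$ and integrate over $\mathcal S_q$. For all large $r$, this gives $\sum_{x\in B_r}\mu_{\delta_x}(\mathcal S_q)\le e^{-c_1r}$. So the projection $\mathbf 1_{\mathcal S_q}(A)$ has finite trace. Its range is spanned by finitely many eigenvectors, and they have the stated decay with $c=c_1$.

It follows that $\delta_o$ lies in the closed span of the eigenvectors with this decay. The decay property does not depend on the root, since ancestral lines merge. By stationarity, every $\delta_x$ lies in that span. Orthonormalizing within each eigenspace completes the proof. ∎

## 5. Absolute continuity

The objective of this section is Theorem 1. For each large $k$, many switches are found which move a given eigenvalue by about $e^{-k}$, with almost additive effects. Averaging over their signs removes the oscillations of $\sigma$ at the scale $e^{-k}$.

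Throughout the section,
$$j=\lfloor k^{1/100}\rfloor,\qquad L=k^{1/200},\qquad\mathcal O=T_{[j+1,\,j+k^2]}.$$
The tree $\mathcal O$ is rooted at $v_{j+1}$, and $m$ is its Green function. Call $\mathcal O$ *typical* if $|\mathcal O|\le k^7$ and its generation $r$ has at least $r^{0.99}$ vertices whenever $\sqrt k\le r\le k^2/2$. On $\Omega_K$, this holds for large $k$, because that generation then consists of all the vertices at distance $j+1+r$ from $o$.

### 5.1. Regular energies

For $1\le r\le k^2/2$, the *pruned tree* $\mathcal O^{(r)}$ is defined as follows. List the vertices $a_1,\dots,a_N$ of generation $r$, off the spine, that have descendants in generation $r+j$. Let $u_i$ be the first such descendant of $a_i$. Delete the descendant tree $t_i$ of $u_i$, but remember its position. Given $\mathcal O^{(r)}$, the $t_i$ are independent GW trees.

An energy $E$ is *safe* for $\mathcal O$ if the following trees are $L$-nonresonant at $E$: the tree $\mathcal O$, the trees $\mathcal O^{(r)}$, and the trees obtained from $\mathcal O$ by flipping one switch. It is *regular* if it is transcendental, $\log(1+|V_1(E)|)$ has all its moments, and
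$$\mathbb P[|\mathcal O|\le k^7,\ E\text{ is not safe for }\mathcal O]=O(k^{-\infty}).$$

**Lemma 11.** *$\sigma$-almost every energy is regular.*

*Proof.* It suffices to consider $\sigma_K$ on $[-K,K]$. By (11), this measure has no atoms. When $|\mathcal O|\le k^7$, the definition of safety involves at most $k^{22}$ eigenvalues. So the integral of the probability displayed above is at most $Ck^{22}\exp(-cL^{1/21})$, which is summable against every power of $k$.

Next, $V_1$ has at most $|B_1|$ poles, and its residues sum to at most $|B_1|$. Hence
$$\int_{-K}^K\mathbb P[|V_1(E)|>e^{2s}]\,\sigma_K(dE)\le\mathbb P[|B_1|>e^s]+\mathbb E\min\big(1,C|B_1|e^{-cs^{1/21}}\big).$$
The right side is $O(s^{-\infty})$, since $\mathbb E|B_1|^{2/5}<\infty$. ∎

Fix a regular $E$ until the end of Subsection 5.2. Constants may now depend on $E$. For a unit vector $\mathbf w\in\mathbb R^2$, put $\mathsf S_g=\log|M_{[1,g]}(E)\mathbf w|$.

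By the proof of Lemma 6, the group generated by the values of $M(E-V_1)$ contains two unipotent matrices with different fixed lines. It is therefore strongly irreducible and proximal. By Furstenberg's theorem [11], the Lyapunov exponent $\gamma$ is positive.

Under these hypotheses and a finite second logarithmic moment, Benoist and Quint [5, Section 4] proved that the norm cocycle is centerable. This means that $\mathsf S_g-\gamma g$ is a martingale plus a bounded coboundary. The martingale increments are bounded by $\log\|M(E-V_i)\|+C$. Burkholder's inequality gives, uniformly in $\mathbf w$,
$$\mathbb E|\mathsf S_g-\gamma g|^p\le C_p\,g^{p/2}\qquad(p\ge2).\tag{12}$$

### 5.2. Switches at a prescribed scale

For a switch $x$ of a tree with root $y$, and a vector $\mathbf w\ne0$, define at $z=E$
$$\Delta(\mathbf w,x)=\frac{g^+-g^-}{(D-g^+D')(D-g^-D')},\qquad(D,D')^{\sf T}=M(y,x)\mathbf w.\tag{13}$$
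This does not depend on the sign of $x$. The numerator is non-zero because $E$ is transcendental. By (2) and (3), $\Delta(e_1,x)$ is the change in $G_y$ when the sign of $x$ goes from $-$ to $+$.

**Lemma 12.** *There is $b_0>0$ such that the following holds for all large $s$ and all unit vectors $\mathbf w$. In a GW tree, pick a switch $x$ uniformly among those whose generation lies in $\mathcal J=[s/\gamma-s^{3/5},s/\gamma+s^{3/5}]$, if there is any. With probability at least $cs^{-8/5}$, a switch is picked and*
$$b_0e^{-2s}\le|\Delta(\mathbf w,x)|\le e^{-2s}.$$

*Proof.* In Kesten's tree, put $\mathbf w_g=M(y_0,y_g)\mathbf w$, so that $\mathsf S_g=\log|\mathbf w_g|$. Call $g$ *suitable* if (13), computed from $(D,D')^{\sf T}=\mathbf w_g$, satisfies the stated bounds.

*Step 1: with probability at least $c$, some $g\in\mathcal J$ is suitable.* Let $\theta$ be the first time at which $\mathsf S_g\ge s+C_1$, where $C_1$ is chosen below. By (12), $\theta+1\in\mathcal J$ with probability tending to $1$.

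By the Markov property and (12), the expected number of visits of $\mathsf S$ to any unit interval is at most $C_2=\sum_g\sup_{\mathbf w}\mathbb P[\mathsf S_g\le1]<\infty$. Decomposing according to the position before the crossing gives
$$\mathbb P[\mathsf S_\theta>s+C_1+C_3]\le C_2\sum_{i\ge0}\mathbb P\big[\log\|M(E-V_1)\|>C_3+i\big]\le\tfrac14$$
for a large constant $C_3$.

Write $\mathbf w_\theta=(p,q)^{\sf T}$. If the next side potential is $V$, then the two factors in the denominator of (13) at time $\theta+1$ are
$$l_\pm(V)=(E-V-g^\pm)p-q.$$
Fix three distinct values of $V$ having positive probability. They are obtained from $B^*$ by letting one child carry a single vertex, $\tau^+$ or $\tau^-$.

For two distinct values $V,V'$, the linear map $(p,q)\mapsto(l_+(V),l_+(V'))$ is invertible. So $|l_+(V)|<c|\mathbf w_\theta|$ for at most one of the three values, and the same holds for $l_-$. For a remaining value, $|\Delta|$ is comparable to $e^{-2\mathsf S_\theta}$, with constants independent of $C_1$. Choosing $C_1$ large and then $b_0$ small completes the step.

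*Step 2: return to the GW tree.* If $y_g$ is a switch of $\hat t^{(g)}$, then that tree has at most $Z_{\mathcal J}=\sum_{g'\in\mathcal J}Z_{g'}$ switches in the generations $\mathcal J$. By (7), the probability in the statement is therefore at least
$$c\sum_{g\in\mathcal J}\mathbb E\big[\mathbf 1\{g\text{ suitable}\}/Z_{\mathcal J}\big].$$
Since $\mathbb EZ_{\mathcal J}\le Cs^{8/5}$, Step 1 and Markov's inequality give the result. ∎

**Proposition 13.** *There is $b_1>0$ such that, for all large $k$ and all integers $\kappa\in[k/2,k+2]$, the following holds. The tree $\mathcal O$ can be constructed together with a $\sigma$-field $\mathcal G$, an event $\mathcal A\in\mathcal G$, and a uniform $\varepsilon\in\{\pm1\}^j$ independent of $\mathcal G$, in such a way that:*

1. *$\mathbb P[\mathcal A^c,\ \mathcal O\text{ typical}]\le k^{-10}$.*
2. *On $\mathcal A$, one has $\mathcal O=\mathcal O(\varepsilon)$, where $(\mathcal O(\varepsilon'))_{\varepsilon'\in\{\pm1\}^j}$ is a $\mathcal G$-measurable family of trees that differ only by flips.*
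3. *On $\mathcal A$, there are $\mathcal G$-measurable reals $\alpha_i$, with $b_1e^{-\kappa}\le|\alpha_i|\le e^{-\kappa}$, such that the Green functions of these trees satisfy, for all $\varepsilon',\varepsilon''$ and $|z-E|\le e^{-10L}$,*
$$|m_{\varepsilon'}(z)|\le2e^L,\qquad\Big|m_{\varepsilon'}(z)-m_{\varepsilon''}(z)-\sum_{i=1}^j\alpha_i(\varepsilon'_i-\varepsilon''_i)\Big|\le e^{-\kappa-L}.\tag{14}$$

*Proof.* Denote the root of $\mathcal O$ by $y$.

*Step 1: construction.* Let $r=\lfloor(\kappa/2-k^{0.52})/\gamma\rfloor$, and consider $\mathcal O^{(r)}$ with its $a_i,u_i,t_i$. At $z=E$, let $W_i$ be the value of $W(y,a_i)$ in $\mathcal O^{(r)}$, and put
$$\mathbf w_i=M(a_i,u_i)e_1,\qquad s_i=\kappa/2+\log|W_i|-\log|\mathbf w_i|.$$
These quantities depend only on $\mathcal O^{(r)}$.

For each $i$ with $s_i\in[k^{0.52}/2,2k^{0.52}]$, apply Lemma 12 to $t_i$, with $s_i$ and $\mathbf w_i/|\mathbf w_i|$. Call $i$ a *success* if a switch $x_i$ is picked and satisfies the bounds of that lemma. For a success, $\Delta_i=\Delta(\mathbf w_i,x_i)$ is the change in $G_{a_i}(E)$ caused by flipping $x_i$, and
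$$\alpha_i=W_i^2\Delta_i/2\qquad\text{satisfies}\qquad\tfrac12b_0e^{-\kappa}\le|\alpha_i|\le e^{-\kappa}.$$

Reveal $\mathcal O^{(r)}$, the skeletons of the $t_i$, the picks, and all signs other than those of the picked switches. This determines the successes, and the hidden signs are still independent and uniform.

If there are at least $j$ successes, renumber them so that they come first. Let $\varepsilon$ consist of the signs of $x_1,\dots,x_j$, and reveal the others. Otherwise, reveal everything and sample $\varepsilon$ independently. Let $\mathcal G$ be the revealed information. Let $\mathcal A$ be the event that there are at least $j$ successes and (14) holds. Only assertion 1 remains to be proved.

*Step 2: a likely event.* Let $\mathcal U$ be the event that $\mathcal O$ is typical, $E$ is safe, $N\ge k^{0.97}$, and
$$\big|\log|M(x,x')e_1|-\gamma g\big|\le\max(g,j)^{0.51}\tag{15}$$
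for every downward path from $x$ to $x'$, of length $g$, which lies in the first $r+j$ generations and is either contained in the spine or disjoint from it.

Given generation $r$, the number $N$ is binomial with success probability at least $c/j$. Its mean is at least $ck^{0.98}$ if that generation has at least $r^{0.99}$ vertices. By (7) and (12), the expected number of paths violating (15) is $O(k^{-\infty})$. Since $E$ is regular, it follows that
$$\mathbb P[\mathcal U^c,\ \mathcal O\text{ typical}]=O(k^{-\infty}).$$

*Step 3: stability.* Consider an $L$-nonresonant tree with at most $k^7$ vertices. Suppose that in (1) the energy $E$ is changed, at each vertex, by a complex amount of modulus at most $e^{-9L}$. The resolvent identity gives $|G'_x|\le2e^L$ and $|G'_x-G_x|\le2e^{-7L}$ for the new Green functions. Then, by (1),
$$|G'_x/G_x-1|=|G'_x|\,|1/G_x-1/G'_x|\le6k^7e^{-6L}.$$
So every product $W$ changes by a factor $1+O(e^{-5L})$. For the strict ancestors of the $a_i$, this also covers changes of the $G_{a_i}$ by at most $e^{-10L}$ each, since these act as changes of the energy at their parents.

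*Step 4: the number of successes.* Work on $\mathcal U$. By (15), $\log|\mathbf w_i|=\gamma j(1+o(1))$. By (3) and (4), deleting $t_i$ changes $G_{a_i}(E)$ by at most $e^{7L}|\mathbf w_i|^{-2}\le e^{-10L}$. So, by Step 3, the value of $W(y,a_i)$ in $\mathcal O$ is $W_i(1+O(e^{-5L}))$.

Split the path from $y$ to $a_i$ at its last spine vertex $x$. By (1) and safety, $e^{-2L}\le|G_x|\le e^L$. Applying (4) and (15) to the two remaining pieces gives $\log|W_i|=-\gamma r+O(k^{0.51})$. Hence $s_i=k^{0.52}(1+o(1))$ for every $i$.

Now condition on any value of $\mathcal O^{(r)}$ for which $N\ge k^{0.97}$ and all the $s_i$ lie in $[k^{0.52}/2,2k^{0.52}]$. The successes are then independent, each with probability at least $ck^{-0.832}$. Their mean number is at least $ck^{0.138}$. So there are fewer than $j$ with probability $O(k^{-\infty})$.

*Step 5: additivity.* Assume that $\mathcal U$ holds and that there are at least $j$ successes. Let $|z-E|\le e^{-10L}$. By safety, both versions of the descendant tree of $a_i$ are $L$-nonresonant at $E$. By (3) and Step 3, flipping $x_i$ changes $G_{a_i}(z)$ by $\Delta_i(1+O(e^{-5L}))$. Moreover, $|\Delta_i|\le e^{-2s_i}$ is much smaller than $e^{-10L}$.

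By Step 3 again, the value of $W(y,a_i)$ at $z$ is $W_i(1+O(e^{-5L}))$ in every tree $\mathcal O(\varepsilon')$, and $|m_{\varepsilon'}(z)|\le2e^L$. Formula (3) now gives
$$m_{\varepsilon'}(z)-m_{\varepsilon''}(z)=\sum_{i=1}^j\alpha_i(\varepsilon'_i-\varepsilon''_i)\big(1+O(e^{-5L})\big),$$
which implies (14). ∎

### 5.3. Proof of Theorem 1

Steps 1 to 4 establish absolute continuity, and Step 5 identifies the support.

*Step 1: a criterion.* Fix $K$. Let $\mathcal E$ be the set of regular $E\in[-K,K]$ for which Proposition 13 holds with $b_1=1/K$ for all $k\ge K$. These sets increase with $K$ and exhaust the regular energies. By Lemma 11, it suffices to prove that the restriction of $\sigma_K$ to the closure $\overline{\mathcal E}$ is absolutely continuous. Constants may now depend on $K$.

Let $\zeta(x)=(1-|x|)_+$ and $\chi_k(\lambda)=\zeta(e^{11L}\operatorname{dist}(\lambda,\mathcal E))$. The functions $\chi_k$ decrease to $\mathbf 1_{\overline{\mathcal E}}$.

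Let $\Phi$ be a real, even Schwartz function whose Fourier transform equals $1$ on $[-\frac1{10},\frac1{10}]$ and vanishes outside $[-\frac13,\frac13]$. Put $\Phi_k(x)=e^k\Phi(e^kx)$ and $\Psi_k=\Phi_{k+1}-\Phi_k$. It is shown below that
$$\|\Psi_k*(\chi_k\sigma_K)\|_{L^1}=O(k^{-2}).\tag{16}$$
The masses of the positive measures $(\chi_k-\chi_{k+1})\sigma_K$ are summable. So (16) implies that $\Phi_k*(\chi_k\sigma_K)$ is a Cauchy sequence in $L^1$. Its limit is a density for $\mathbf 1_{\overline{\mathcal E}}\sigma_K$.

By duality, (16) amounts to a uniform bound on $\int f\chi_k\,d\sigma_K$, where $f=\Psi_k*f_0$ and $|f_0|\le1$. Such a function satisfies $|f|\le C$ and $\operatorname{Lip}(f)\le Ce^k$.

*Step 2: reduction to a finite tree and to few windows.* The functions $\zeta_p(\lambda)=\zeta(e^{11L}\lambda-p)$, $p\in\mathbb Z$, form a partition of unity. Let $\mathcal I$ be the set of $p$ such that $\zeta_p$ is non-zero somewhere on $\Lambda_j$. It depends only on $T_j$, and on $\Omega_K$ it has at most $2j^3$ elements. The function $\vartheta=\sum_{p\in\mathcal I}\zeta_p$ equals $1$ on $\Lambda_j$ and is $e^{11L}$-Lipschitz.

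Apply Lemma 10 to $1-\vartheta$ with $r=j$, and to $f\chi_k\vartheta$ with $r=j+k^2$. Together with Corollary 7, this gives
$$\int f\chi_k\,d\sigma_K=\mathbb E\Big[\mathbf 1_{\Omega_K}\sum_{p\in\mathcal I}\int f\chi_k\zeta_p\,d\nu\Big]+O(k^{-\infty}),\tag{17}$$
where $\nu$ is the spectral measure of $\xi_j$ in $T_{j+k^2}$, the extension of $T_j$ by $\mathcal O$.

Condition on $T_j$, with $|T_j|\le j^3$, and on the bushes beyond $\mathcal O$. This does not affect the law of $\mathcal O$. Fix $p\in\mathcal I$ such that $\chi_k\zeta_p$ is not identically zero. Choose $E\in\mathcal E$ within $3e^{-11L}$ of every point of the support of $\zeta_p$.

*Step 3: the eigenvalues in one window.* Drop the index $j$ from $P_j,Q_j,H_j$. Put $h=Q-mP$ and $\Theta=\exp(k^{1/4})$. Let $\mathbb D$ be the disc $|z-E|\le e^{-10L}$, and let $\mathbb D'$ be the concentric disc of half the radius. Suppose that $|m|\le2e^L$ on $\mathbb D$. By Proposition 13, this fails on a part of $\Omega_K$ of probability at most $k^{-10}$.

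By the coefficient bounds and Cauchy's estimates, $P,H,h$ and their first two derivatives are bounded by $\Theta$ on $\mathbb D'$. By (8) and (9), the atoms of $\nu$ in $\mathbb D'$ are zeros of $h$.

Any zero $\lambda\in\mathbb D'$ of $h$ is a pole of the resolvent entry $P/h$. It is therefore real and simple, with residue $\omega(\lambda)\in(0,1]$. Since $Q=mP$ at $\lambda$, (8) and (10) give, at this point,
$$|P|\ge\Theta^{-1},\qquad\omega=\frac P{h'}\in[\Theta^{-2},1],\qquad|h'|\ge\Theta^{-1},\qquad\nu(\{\lambda\})=\frac{H^2}{Ph'}.\tag{18}$$
Consequently, $\int f\chi_k\zeta_p\,d\nu=\sum_{k/2\le\kappa\le k+2}J_\kappa$, where
$$J_\kappa=\sum_{\lambda:\,h(\lambda)=0}f(\lambda)w_\kappa(\lambda),\qquad w_\kappa(\lambda)=\nu(\{\lambda\})\,\chi_k(\lambda)\,\zeta_p(\lambda)\,\zeta\big(\log\omega(\lambda)+k+1-\kappa\big).$$
Put $J_\kappa=0$ when the bound on $m$ fails. In all cases $|J_\kappa|\le C$.

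*Step 4: averaging over the signs.* Fix $\kappa$, apply Proposition 13, and condition on $\mathcal G$. On $\mathcal A$, the event $\Omega_K$ does not depend on $\varepsilon$, because it is invariant under flips. Assume that both events hold.

By (14), the functions $h_\varepsilon$ and their derivatives vary with $\varepsilon$ by at most $e^{-0.4k}$ on $\mathbb D'$. Let $\lambda$ be a zero of $h_{\varepsilon'}$ within $4e^{-11L}$ of $E$. By (18), $|h_{\varepsilon'}(z)|\ge|z-\lambda|/(2\Theta)$ for $|z-\lambda|\le\Theta^{-3}$. By Rouché's theorem, every $h_\varepsilon$ has exactly one zero in this disc, and that zero lies within $e^{-k/3}$ of $\lambda$.

So the zeros contributing to $J_\kappa$ belong to disjoint branches $\varepsilon\mapsto\lambda(\varepsilon)$. There are at most $|T_{j+k^2}|\le k^7$ branches. By (18), the weight $w_\kappa$ varies by $O(e^{-k/4})$ along each of them.

On a given branch, choose $\varepsilon^\circ$ at which $w_\kappa\ne0$, and let $\lambda^\circ,\omega^\circ$ be the corresponding values. Then $e^{-k-2}\le\omega^\circ e^{-\kappa}\le e^{-k}$. Since $h_\varepsilon(\lambda^\circ)=-P(\lambda^\circ)(m_\varepsilon-m_{\varepsilon^\circ})(\lambda^\circ)$, the mean value theorem and (14) give
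$$\begin{aligned}\lambda(\varepsilon)-\lambda^\circ&=\omega^\circ\,(m_\varepsilon-m_{\varepsilon^\circ})(\lambda^\circ)\,\big(1+O(e^{-k/4})\big)\\&=e^{-k}\sum_{i=1}^j\bar\alpha_i(\varepsilon_i-\varepsilon^\circ_i)+O(e^{-k-L}),\end{aligned}$$
where $\bar\alpha_i=e^k\omega^\circ\alpha_i$ satisfies $e^{-2}/K\le|\bar\alpha_i|\le1$.

Let $g$ be the convolution of $\Psi_0$ with the law of $\sum_i\bar\alpha_i\varepsilon_i$. It follows that the average of $f(\lambda(\varepsilon))$ over $\varepsilon$ has modulus at most $\|g\|_{L^1}+O(e^{-L})$. The Fourier transform
$$\hat g(t)=\hat\Psi_0(t)\prod_{i=1}^j\cos(\bar\alpha_it)$$
is supported in $\frac1{10}\le|t|\le1$, where each cosine has modulus at most $1-c$. Hence
$$\|g\|_{L^1}\le C\big(\|\hat g\|_{L^2}+\|\hat g'\|_{L^2}\big)\le Cj(1-c)^{j-1}.$$

Summing over the branches gives $\mathbb E[J_\kappa\mid\mathcal G]=O(k^{-\infty})$ on $\mathcal A\cap\Omega_K$. By assertion 1 of Proposition 13, $\mathbb E[J_\kappa\mathbf 1_{\Omega_K}]=O(k^{-10})$. There are $O(j^3k)$ pairs $(p,\kappa)$, so (17) yields (16).

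*Step 5: the support.* All degrees are at most $d_{\max}+1$, so $\|A\|\le2\sqrt{d_{\max}}$. Conversely, recall that $d\ge2$ was an arbitrary integer with $\pi(d)>0$. It suffices to show that $\sigma(J)>0$ for every non-empty open interval $J\subset(-2\sqrt d,2\sqrt d)\setminus\{0,\pm\sqrt d\}$.

Condition $T_0$ to be the complete $d$-ary tree of height $q$. Then $\mathcal C_0$ consists of the radial functions. The eigenvalues on $\mathcal C_0$ are $2\sqrt d\cos(\pi i/(q+2))$, $1\le i\le q+1$, and the unit eigenvectors satisfy $y(o)^2\le2/(q+2)$. For large $q$, choose such a $y$ whose eigenvalue $\lambda$ is near the center of $J$. Since $\|(A-\lambda)y\|=|y(o)|$ is small, $\mu_y(J)>0$ whatever the rest of $T$ is.

Condition also $B_1,\dots,B_{j_0}$ to belong to $\{B^*,B^{**}\}$. For large $j_0$, Corollary 7 gives $\Pi y=y_{j_0}$ with positive probability. By Lemma 4, $y-y_{j_0}$ is a sum of eigenvectors with eigenvalues in $\{0,\pm\sqrt d\}$. On this event, $\mu_{\Pi y}(J)=\mu_y(J)>0$.

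Thus $\mathbf 1_J(A)\Pi\ne0$ with positive probability. By stationarity, $\sigma(J)>0$. ∎

## 6. Local statistics of conditioned Galton-Watson trees

This section proves Theorem 3. By (F2), the descendant tree of a vertex occupies an interval of integers. So, by Lemma 10, most eigenvalues are determined to precision $o(1/n)$ by short stretches of the increment sequence.

Put $Y_i=X_{i-1}$. A finite word is *complete* if its partial sums are negative and its total is $-1$. Complete words code finite ordered trees, by listing the offspring numbers minus one in depth-first order, children before parents. If $(Y_a,\dots,Y_b)$ is complete, then it codes the descendant tree of $b$.

Let $\mathbb P_n$ be the law of $(Y_1,\dots,Y_n)$ conditioned to have sum $-1$. By the cycle lemma [13], exactly one cyclic shift of this word is complete, and it codes $\mathcal T_n$. The proper suffixes of a complete word have non-negative sums, so a shorter complete factor cannot straddle the point where the cycle is cut. Such a factor therefore codes a descendant tree of $\mathcal T_n$.

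*Proof of Theorem 3.* Put
$$k=\lceil\log n\rceil,\qquad j=\lfloor k^{1/100}\rfloor,\qquad r=k^2,\qquad\ell=k^{10}.$$
Divide $\{1,\dots,n\}$ into $\lfloor n/\ell\rfloor$ blocks of length $\ell$ and a remainder. The record graph restricted to a block is a forest $\mathfrak B$ which depends only on the letters in the block.

For fixed $p$, the letters of $p$ blocks, with total $s$, have density
$$\mathbb P[S_{n-p\ell}=-1-s]\,/\,\mathbb P[S_n=-1]\tag{19}$$
under $\mathbb P_n$ with respect to $\mathbb P$. By the local limit theorem, this density is bounded. It tends to $1$ uniformly over the attainable $s$ with $|s|\le pn^{1/4}$.

For a forest $t$, write $N_F(t,E)=\sum_\lambda F(n(\lambda-E))$, where the eigenvalues of $t$ are counted with multiplicity.

*Step 1: cutting into blocks.* Call a vertex $x$ of a block *inner* if the block contains a complete factor in whose tree $x$ has depth $r$, and if this tree, viewed as $T_r$ with $o=x$, satisfies
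$$|T_r|\le r^3,\qquad|T_j|\le j^3,\qquad\beta_r\le1/k.$$
By Lemmas 5 and 10, and since $r^3=o(\ell)$, the expected proportion of inner vertices tends to $1$ under $\mathbb P$. By (19), it also does under $\mathbb P_n$.

For $|f_0|\le1$, the function $f(\lambda)=n\int f_0(E)F(n(\lambda-E))\,dE$ satisfies $|f|\le C$ and $\operatorname{Lip}(f)\le Cn$. By Lemma 10, its integral against the spectral measure of an inner vertex is the same, up to a uniform $o(1)$, in every extension of $T_r$. Taking the supremum over $f_0$ and summing over the vertices gives
$$\mathbb E_n\int\Big|N_F(\mathcal T_n,E)-\sum_{\mathfrak B}N_F(\mathfrak B,E)\Big|\,dE\to0,\tag{20}$$
and, under $\mathbb P$,
$$\int\Big|\frac n\ell\,\mathbb EN_F(\mathfrak B,E)-n\int F(n(\lambda-E))\,\mu(d\lambda)\Big|\,dE\to0.$$
Apply the latter to $F^\flat=1-e^{-F}$. By Lebesgue's differentiation theorem,
$$\frac n\ell\,\mathbb EN_{F^\flat}(\mathfrak B,E)\to\theta(E):=\rho(E)\int F^\flat\quad\text{locally in measure}.\tag{21}$$

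*Step 2: a block rarely contributes two eigenvalues.* Call an eigenvalue of $\mathfrak B$ *crowded* if it is multiple or lies within $n^{-1/2}$ of another one. Let $\mathcal Z_n$ be the closed $n^{-1/2}$-neighborhood of the eigenvalues of all trees with at most $j^3$ vertices. There are $n^{o(1)}$ such eigenvalues. The *claim* is that the expected number of crowded eigenvalues outside $\mathcal Z_n$ is $o(\ell)$.

This number is the sum of the masses which the spectral measures of the vertices give to those eigenvalues. So it suffices to bound the contribution of an inner vertex, which can be taken as $o$.

By interlacing, a crowded eigenvalue lies within $n^{-1/2}$ of $\operatorname{spec}(\mathfrak B\setminus\{v_j\})$. If it is outside $\mathcal Z_n$, it thus lies within $n^{-1/2}$ of $\operatorname{spec}(\mathfrak B\setminus T_j)$. Moreover, outside $\mathcal Z_n$, the spectral measures of $\delta_o$ and $\xi_j$ coincide.

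By (F2), the forest $\mathfrak B\setminus T_j$ is determined by the ordered tree outside $T_j$ and by the endpoints of the interval occupied by $T_j$. The former is independent of $T_j$, and there are at most $j^6$ possibilities for the latter. For each possibility, apply Proposition 8 to at most $\ell$ intervals of length $2n^{-1/2}\le\exp(-j^{21})$. The expected contribution is at most $Cj^6\ell e^{-cj}=o(1)$, which proves the claim.

For large $n$, the difference $N_{F^\flat}(\mathfrak B,E)-(1-e^{-N_F(\mathfrak B,E)})$ lies between $0$ and the sum of $F^\flat(n(\lambda-E))$ over the crowded $\lambda$. The $n^{-1/2}$-neighborhood of $\mathcal Z_n$ has Lebesgue measure tending to $0$. By the claim, the expectation of the difference has integral $o(\ell/n)$ over the complement of this neighborhood. So (21) gives
$$\frac n\ell\,\mathbb E\big[1-e^{-N_F(\mathfrak B,E)}\big]\to\theta(E)\quad\text{locally in measure}.\tag{22}$$

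*Step 3: the conditioning.* Given the letters, mark each block independently with probability $1-e^{-N_F(\mathfrak B,E)}$. If $s$ is the sum of the letters of a block, then
$$\int\frac n\ell\,\mathbb P\big[\text{the block is marked},\ |s|>n^{1/4}\big]\,dE\le\|F\|_{L^1}\,\mathbb P[|s|>n^{1/4}]\to0.$$
Every subsequence has a further subsequence along which, for almost every $E$, this integrand tends to $0$ and (22) holds.

For such an $E$, the properties of (19) show that the $p$-th factorial moment of the number of marked blocks under $\mathbb P_n$ tends to $\theta(E)^p$, for every $p$. This number is therefore asymptotically Poisson with mean $\theta(E)$, and
$$\mathbb E_n\exp\Big(-\sum_{\mathfrak B}N_F(\mathfrak B,E)\Big)=\mathbb P_n[\text{no block is marked}]\to e^{-\theta(E)}.$$
Bounded convergence and (20) complete the proof. ∎

## References

[1] M. Aizenman and S. Warzel. The canopy graph and level statistics for random operators on trees. *Math. Phys. Anal. Geom.* 9 (2006).

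[2] D. Aldous. Asymptotic fringe distributions for general families of random trees. *Ann. Appl. Probab.* 1 (1991).

[3] A. Arras and C. Bordenave. Existence of absolutely continuous spectrum for Galton-Watson random trees. arXiv:2105.10177.

[4] F. Baccelli and B. Roy Choudhury. Genealogies of records of stochastic processes with stationary increments as unimodular trees. arXiv:2403.05657.

[5] Y. Benoist and J.-F. Quint. Central limit theorem for linear groups. *Ann. Probab.* 44 (2016).

[6] S. Bhamidi, S. N. Evans and A. Sen. Spectra of large random trees. *J. Theoret. Probab.* 25 (2012).

[7] C. Bordenave, A. Sen and B. Virág. Mean quantum percolation. *J. Eur. Math. Soc.* 19 (2017).

[8] J. Bourgain. An application of group expansion to the Anderson-Bernoulli model. *Geom. Funct. Anal.* 24 (2014).

[9] E. Breuillard and P. Varjú. On the dimension of Bernoulli convolutions. *Ann. Probab.* 47 (2019).

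[10] R. Carmona, A. Klein and F. Martinelli. Anderson localization for Bernoulli and other singular potentials. *Comm. Math. Phys.* 108 (1987).

[11] H. Furstenberg. Noncommuting random products. *Trans. Amer. Math. Soc.* 108 (1963).

[12] J. Z. Imbrie. Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder. *Rev. Math. Phys.* 33 (2021).

[13] S. Janson. Simply generated trees, conditioned Galton-Watson trees, random allocations and condensation. *Probab. Surv.* 9 (2012).

[14] R. Lyons, R. Pemantle and Y. Peres. Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes. *Ann. Probab.* 23 (1995).

[15] K. Mahler. An inequality for the discriminant of a polynomial. *Michigan Math. J.* 11 (1964).

[16] N. Minami. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. *Comm. Math. Phys.* 177 (1996).

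[17] J. Salez. Spectral atoms of unimodular random trees. arXiv:1609.09374.

[18] C. Shubin, R. Vakilian and T. Wolff. Some harmonic analysis questions suggested by Anderson-Bernoulli models. *Geom. Funct. Anal.* 8 (1998).

[19] B. Simon and T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. *Comm. Pure Appl. Math.* 39 (1986).

[20] P. Varjú. Absolute continuity of Bernoulli convolutions for algebraic parameters. *J. Amer. Math. Soc.* 32 (2019).
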